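\documentclass{article}
\usepackage[letterpaper, hmarginratio=1:1]{geometry}
\usepackage{amsmath, amsthm, amssymb, hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{theorema}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
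\newcommand{\kk}{\mathfrak{k}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\ve}{v^{\mathrm{eff}}}
\newcommand{\ql}{\mathrm{ql}}
\DeclareMathOperator{\Cov}{Cov}

\title{Langevin dynamics for a heavy particle in the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Toda lattice at thermal equilibrium when one of its particles has a large mass $M$. At every temperature and pressure, we prove that on time scale $M$ this particle converges to the solution of the Langevin equation, with an explicit friction coefficient. On all longer time scales that are $o(M^2/\log^2 M)$, it converges to the overdamped equation, and so to a Brownian motion if there is no external force. Such limits were known for harmonic baths, ideal gases, and gases of vanishing density; here the bath interacts nonlinearly at fixed density. To prove them, we regard the heavy particle as a moving wall and replace it by a source in a reflected lattice. We compute the response to this source from linearized generalized hydrodynamics, which we obtain from an averaged form of the scattering relation for Toda quasiparticles.
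\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Mechanical Brownian motion and the main result}

Deriving Brownian motion from Newton's laws is a classical problem in nonequilibrium statistical mechanics. In its standard formulation, a particle of mass $M\gg1$ is immersed in a bath of particles of unit mass, the initial state is sampled from a Gibbs measure, and the evolution is deterministic. Formal arguments of Lebowitz--Rubin \cite{LR63} and Mazur--Oppenheim \cite{MO70} predict that, over times of order $M$, the force exerted by the bath reduces to a linear friction and a white noise. The heavy particle should therefore obey the Langevin equation; see the book of Spohn \cite{Spo91} for an account.

Existing proofs concern baths that are linear, free, or dilute. Harmonic chains were treated by Rubin \cite{Rub60} and Ford--Kac--Mazur \cite{FKM65}. Ideal gases, whose atoms do not interact with each other, were treated by Holley \cite{Hol71}, D\"urr--Goldstein--Lebowitz \cite{DGL81}, and Kusuoka--Liang \cite{KL10}. For the ideal gas on the line, Sz\'asz--T\'oth \cite{ST87} further obtained a Brownian limit on time scales $M\ll T\ll M^{2-\varepsilon}$. Bodineau--Gallagher--Saint-Raymond \cite{BGS18} allowed collisions between atoms in the Boltzmann--Grad limit, where the density tends to zero. To our knowledge, the Langevin equation had not been derived for any bath that interacts nonlinearly at fixed positive density (apart from hard rods, which a change of variables turns into an ideal gas).

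In this paper we derive it for the Toda lattice \cite{Tod67}. The positions $(q_i)_{i\in\Z}$ evolve under
\[
m_i\,\partial_t^2q_i=e^{q_{i-1}-q_i}-e^{q_i-q_{i+1}},\qquad m_0=M,\qquad m_i=1\ \text{ for } i\ne0.
\]
When $M=1$, this system is integrable \cite{Fla74}, and its large scale behavior was predicted by Doyon \cite{Doy19} and Spohn \cite{Spo20a,Spo20b} using generalized hydrodynamics. At sufficiently small positive density, Aggarwal \cite{Agg25a,Agg25b} and Aggarwal--Nicoletti \cite{AN26a,AN26b} established the effective velocities, equilibrium fluctuations, and hydrodynamic limit given by this theory. In particular, \cite{AN26a} shows that a tagged particle of unit mass converges to a Brownian motion. These works rely on the conservation of the spectrum of the Lax matrix, which fails once $M\ne1$.

We sample the initial data from thermal equilibrium at temperature one and an arbitrary pressure $\theta>0$ (other temperatures reduce to this case by scaling). Define
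\begin{equation}\label{eq:gamma}
n(\lambda)=\Big(\sqrt{2\pi}\int_\R(\cosh 2u)^{-\theta}e^{\lambda^2(\tanh u)^2/2}\,du\Big)^{-1},
\qquad
\gamma=2\int_\R\frac{|n'(\lambda)|^3}{n(\lambda)^2}\,d\lambda .
\end{equation}
The following is a special case of our main result, whose full version also allows an external potential to act on the heavy particle.

\begin{theorema}{A}[Theorem \ref{thm:main}]
As $M\to\infty$, the rescaled velocity $M^{1/2}(\partial_tq_0)(Mt)$ converges in law to the stationary solution of
\[
dY=-\gamma Y\,dt+\sqrt{2\gamma}\,dB .
\]
If $M\ll T\ll M^2/\log^2M$, then $T^{-1/2}(q_0(Tt)-q_0(0))$ converges in law to a Brownian motion of variance $2/\gamma$.
\end{theorema}

We do not address longer time scales, and in particular the limit $T\to\infty$ at fixed $M\neq1$.

\subsection{Friction and noise}

Theorem A follows from a description of the force on the heavy particle, which takes the same form on all of the above time scales.

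\begin{theorema}{B}[Theorem \ref{thm:force}]
If $M\le T\ll M^2/\log^2M$, then
\[
\int_0^{Tt}\big(e^{q_{-1}-q_0}-e^{q_0-q_1}\big)\,ds=-\gamma\big(q_0(Tt)-q_0(0)\big)+\sqrt{2\gamma T}\,B_M(t),
\]
where $B_M$ converges in law to a standard Brownian motion that is independent of the initial state of the heavy particle.
\end{theorema}

The formula for $\gamma$ has the following interpretation. According to generalized hydrodynamics, a small disturbance of equilibrium decomposes into normal modes, indexed by a spectral parameter $\lambda$ and traveling at velocities $\ve(\lambda)$. In particular, a momentum disturbance splits into parts with different velocities, distributed according to a probability measure $\sigma$. The heavy particle reflects the modes that reach it, and the resulting recoil is the noise. By moving it also emits modes on both sides, and the momentum they carry away is the friction. This leads to $\gamma=2\int|v|\,\sigma(dv)$, which equals the expression in \eqref{eq:gamma}.

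For a harmonic chain with sound speed $c$, the measure $\sigma$ would be supported on $\pm c$, giving the value $2c$ from \cite{Rub60}. As $\theta\to0$, \eqref{eq:gamma} gives $\gamma\sim4\theta\sqrt{2/\pi}$, which is the friction of an ideal gas of density $\theta$ \cite{Hol71}.

\subsection{Proof strategy}

The motion of the heavy particle is determined by the bath, so we must compute the response of the bath to a forcing that is correlated with it. We do this in three steps.

First, we reflect the particles to the right of the origin, as is done for the Toda shock problem \cite{VDO91}. This produces a lattice on $\Z$ that solves the equal mass equations, except at two bonds. Each conservation law then acquires a source at the origin. The useful observation is that the source of the charge $\operatorname{Tr}f(\bL)$, where $\bL$ is the Lax matrix, is the velocity of the heavy particle multiplied by a \emph{current}, namely that of $\operatorname{Tr}f'(\bL)$. Time integrals of currents obey diffusive bounds because of the conservation laws alone. A dyadic argument as in Young integration \cite{You36} therefore lets us replace this current by its mean, with a relative error of order $T^{1/2}M^{-1}\log M$. No ergodic property of the dynamics near the heavy particle is needed.

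Second, we show that away from the origin the fluctuations of the charges are transported linearly (Proposition \ref{prop:modes}). For small $\theta$, this statement is closely related to the fluctuation results of \cite{AN26a}; we give an independent proof for all $\theta$. It starts from the identity behind the asymptotic scattering relation of \cite{Agg25a,AN26b}. For the open Toda lattice with eigenvalues $\lambda_k$ and unit eigenvectors $u_k$, the quantity
\begin{equation}\label{eq:thouless}
q_x+2\log\big|\det(\lambda_k-\bL^{[1,x-1]})\big|-\log u_k(x)^2
\end{equation}
does not depend on $x$, and by a result of Moser \cite{Mos75} it grows at the constant rate $\lambda_k$. In \cite{Agg25a,AN26b}, it is evaluated at a localization center of $u_k$. We instead average it over $x$ with the weights $u_k(x)^2$, and control the singular logarithms by comparing the minors on both sides of $x$, as in \cite[Lemma 4.2]{AN26b}. This yields a deterministic estimate (Proposition \ref{prop:scat}) that requires no eigenvector localization. It is quadratic in the charges and currents, and we linearize it by adapting the factorization argument of Zamolodchikov \cite{Zam04}.

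Third, we solve the resulting transport equation with its source, and read off the force from the change in the momentum on each side of the heavy particle.

\section{Results}

\subsection{Model definition}

Fix a real number $\theta>0$ and a function $U:\R\to\R$. Given $M,T\ge1$, set $m_0=M$ and $m_i=1$ for $i\ne0$. We write $r_i=q_{i+1}-q_i$ and $a_i=e^{-r_i/2}$, and consider the equations
\begin{equation}\label{eq:dyn}
\partial_tq_i=b_i,\qquad m_i\,\partial_tb_i=a_{i-1}^2-a_i^2-\1_{i=0}\cdot T^{-1/2}U'(T^{-1/2}q_0),\qquad i\in\Z .
\end{equation}

\begin{assumption}[Potential and initial data]\label{ass:data}
The function $U$ is $C^2$ with bounded second derivative. Either it is periodic (for example, $U=0$), or $U(x)\ge c|x|-C$ for some $c,C>0$. Let $\pi_U$ be the probability measure with density proportional to $e^{-U}$, on one period in the first case and on $\R$ in the second. At time $0$, the variables $q_0$, $(a_i)$, and $(b_i)$ are mutually independent. The law of $T^{-1/2}q_0$ is $\pi_U$, each $b_i$ is a centered Gaussian of variance $m_i^{-1}$, and each $a_i^2$ has density $\Gamma(\theta)^{-1}x^{\theta-1}e^{-x}$ on $\R_{>0}$.
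\end{assumption}

The following lemma is proved in Section \ref{subsec:speed}.

\begin{lem}\label{lem:exist}
Adopt Assumption \ref{ass:data}. Almost surely, \eqref{eq:dyn} has a unique solution on $t\in\R$ such that $\sup_{|s|\le t}(a_i(s)+|b_i(s)|)=O(|i|^{1/2})$ as $|i|\to\infty$, for each $t$. The process $((a_i,b_i)_{i\in\Z},T^{-1/2}q_0)$ is stationary, where its last coordinate is taken modulo the period if $U$ is periodic.
\end{lem}

We call the case $M=1$, $U=0$ the \emph{homogeneous lattice}. It solves
\begin{equation}\label{eq:hom}
\partial_ta_i=\tfrac12a_i(b_i-b_{i+1}),\qquad\partial_tb_i=a_{i-1}^2-a_i^2 .
\end{equation}

\begin{rem}
When $U=0$, replacing $q_i(t)$ by $q_i(\beta^{1/2}t)-i\log\beta$ maps equilibrium at inverse temperature $\beta$ and pressure $P$ to the above, with $\theta=\beta P$. The friction in the original variables is then $\beta^{-1/2}\gamma$.
\end{rem}

\subsection{Langevin limit}

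\begin{assumption}[Time scale]\label{ass:time}
Adopt Assumption \ref{ass:data} with $M\ge2$, and let $T=T(M)\ge M$ satisfy $TM^{-2}(\log M)^2\to0$ as $M\to\infty$. Denote the velocity of the heavy particle by $V=b_0$, and set
\[
X_M(t)=T^{-1/2}q_0(Tt),\qquad Y_M(t)=M^{1/2}V(Tt).
\]
\end{assumption}

Recall $\gamma$ from \eqref{eq:gamma}; it is positive and finite by Lemma \ref{lem:dos} below. Let $X_0$, $Y_0$, and $B$ be independent, where $X_0$ has law $\pi_U$, $Y_0$ is a standard Gaussian, and $B$ is a standard Brownian motion.

\begin{thm}\label{thm:main}
Adopt Assumption \ref{ass:time}. The following two statements hold as $M\to\infty$.
\begin{enumerate}
\item If $T=M$, then $(X_M,Y_M)$ converges in law to the solution of
\[
dX=Y\,dt,\qquad dY=-U'(X)\,dt-\gamma Y\,dt+\sqrt{2\gamma}\,dB,\qquad (X(0),Y(0))=(X_0,Y_0).
\]
\item If $T/M\to\infty$, then $X_M$ converges in law to the solution of
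\[
\gamma\,dX=-U'(X)\,dt+\sqrt{2\gamma}\,dB,\qquad X(0)=X_0 .
\]
\end{enumerate}
\end{thm}

\subsection{Force law}

We deduce Theorem \ref{thm:main} from the next result. Define the rescaled impulses
\[
I_+(t)=T^{-1/2}\int_0^{Tt}(a_0^2-\theta)\,ds,\qquad I_-(t)=T^{-1/2}\int_0^{Tt}(a_{-1}^2-\theta)\,ds,\qquad I=I_--I_+ .
\]

\begin{thm}\label{thm:force}
Adopt Assumption \ref{ass:time}, and define $B_M$ by
\[
I(t)=-\gamma\big(X_M(t)-X_M(0)\big)+\sqrt{2\gamma}\,B_M(t).
\]
Then $(X_M(0),Y_M(0),B_M)$ converges in law to $(X_0,Y_0,B)$ as $M\to\infty$.
\end{thm}

Both theorems are proved in Section \ref{subsec:proofs}.

\begin{rem}
The theorems persist if $(X_M(0),Y_M(0))$ and $(X_0,Y_0)$ are instead given any fixed law that is absolutely continuous with respect to the one above. This follows by approximating its density in $L^1$ by bounded continuous functions.
\end{rem}

\subsection{Notation}

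Convergence of processes refers to the topology of locally uniform convergence. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Constants $C$ may change between lines and depend on $\theta$, $U$, and any fixed test functions, observables, or macroscopic times, but never on $M$ or $T$. The \emph{Lax matrix} $\bL$ is the symmetric tridiagonal matrix with $L_{ii}=b_i$ and $L_{i,i+1}=a_i$, and $\bL^{J}$ is its principal block on an interval $J$. We set $(\bT f)(\lambda)=2\int\log|\lambda-\mu|f(\mu)\,d\mu$. Finally, $\cC$ is the algebra of $C^1$ functions $h:\R\to\R$ such that $|h|+|h'|$ grows at most polynomially.

\section{Proof of the force law}\label{sec:outline}

In this section we prove Theorems \ref{thm:main} and \ref{thm:force}, assuming several intermediate results that are established in later sections. Sections \ref{subsec:charges} and \ref{subsec:modes} concern only the homogeneous lattice.

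\subsection{Charges and currents}\label{subsec:charges}

We use the Hilbert space of extensive observables, as in \cite{Spo91,Doy22}. An \emph{observable} is a square integrable function $G$ of the configuration $(a_i,b_i)_{i\in\Z}$ of the homogeneous lattice. We denote its mean by $\overline G$, its translate to site $x$ by $G_x$, and its value at time $t$ by $G(t)$. It has \emph{range} $d$ if it depends only on the sites $|i|\le d$. Let $\cA$ be the set of polynomials in finitely many of the variables $a_i,b_i,r_i$. If $G\in\cA$, then its time derivative $\dot G$ also lies in $\cA$.

We call $G$ \emph{quasilocal} if $G=\sum_dG^{(d)}$, where $d$ runs over powers of two, $G^{(d)}$ has range $d$, and $\sum_dd^{1/2}\|G^{(d)}\|_2<\infty$. Let $\|G\|_{\ql}$ be the infimum of this sum. If $G$ and $G'$ have ranges $d\le d'$, then $\sum_x|\Cov(G_x,G')|$ is the covariance of $G'$ with a signed sum of $O(d')$ translates of $G$. By independence, it is at most $C(dd')^{1/2}\|G\|_2\|G'\|_2$. Hence, for all quasilocal observables,
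\begin{equation}\label{eq:summable}
\sum_{x\in\Z}|\Cov(G_x,G')|\le C\|G\|_{\ql}\|G'\|_{\ql}.
\end{equation}
Let $\cH$ be the Hilbert space obtained from them, by quotient and completion, under the nonnegative form $\langle G,G'\rangle=\sum_x\Cov(G_x,G')$. In $\cH$, constants vanish, $G_x=G$, and $\cA$ is dense. The next lemma is proved in Section \ref{subsec:speed}.

\begin{lem}\label{lem:group}
For $G\in\cA$, the norm $\|G(t)\|_{\ql}$ is locally bounded in $t$. There is a strongly continuous group $(\cU_t)$ of isometries of $\cH$ such that $\cU_tG=G(t)=G+\int_0^t\cU_s\dot G\,ds$ for all $G\in\cA$.
\end{lem}

Let $\bP$ be the orthogonal projection onto the vectors fixed by $(\cU_t)$. Then $\bP\dot G=0$ for $G\in\cA$, and $t^{-1}\int_0^t\cU_{\pm s}\,ds\to\bP$ strongly by the mean ergodic theorem.

For $k\in\{1,2\}$, let $\cB_k$ be the closure of the polynomials on $\R^k$ under the norm
\[
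\|f\|_*=\sup_{R\ge1}e^{-R^{3/2}}\|f\|_{C^{3/4}([-R,R]^k)} .
\]

\begin{definition}[Charges]
A \emph{charge} is a pair $\ff=(f,c)\in\cB_1\times\R$, and we abbreviate $(f,0)$ by $f$. Its reflection is $\check\ff=(f(-\,\cdot),c)$. If $f$ is a polynomial, we call $\ff$ \emph{polynomial} and define its density and current by
\[
\kk_x[\ff]=f(\bL)_{xx}+c\,r_x,\qquad\jj_x[\ff]=a_xf(\bL)_{x,x+1}-c\,b_{x+1}.
\]
We omit the subscript when $x=0$.
\end{definition}

The equations \eqref{eq:hom} are equivalent to $\partial_t\bL=[\mathbf B,\bL]$, where $\mathbf B$ is tridiagonal and skew-symmetric with $B_{i+1,i}=a_i/2$. Thus $\partial_tf(\bL)=[\mathbf B,f(\bL)]$, which gives
\begin{equation}\label{eq:cons}
\partial_t\kk_x[\ff]=\jj_{x-1}[\ff]-\jj_x[\ff].
\end{equation}
By Lemma \ref{lem:extend} below, $\kk$ and $\jj$ extend to bounded linear maps from all charges to $\cH$. By \eqref{eq:cons} and Lemma \ref{lem:group}, we have $\bP\kk[\ff]=\kk[\ff]$.

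\subsection{Normal modes}\label{subsec:modes}

Recall $n$ from \eqref{eq:gamma}, and define
\[
\varrho=\partial_\theta n,\qquad w=-\frac{n'}{n},\qquad\ve=\frac{nw}{\varrho},\qquad\alpha=\E[r_0]=-\frac{\Gamma'(\theta)}{\Gamma(\theta)} .
\]
The following lemma is proved in Appendix \ref{app:dos}. Its second part is due to Spohn \cite{Spo20a} and Mazzuca \cite{Maz22}, and its third part is the differentiated thermodynamic Bethe ansatz equation of \cite{Spo20a}.

\begin{lem}\label{lem:dos}
The following three statements hold.
\begin{enumerate}
\item The functions $n$ and $\varrho$ are even and positive, and $n(\lambda)\le Ce^{-\lambda^2/4}$. The functions $w$, $\varrho/n$, and $n/\varrho$ belong to $\cC$, and $|\ve(\lambda)|\le C|\lambda|$.
\item For every polynomial $f$, we have $\overline\kk[f]=\int f\varrho$.
\item We have $\varrho/n=\alpha+\bT\varrho$ and $w=\lambda+\bT(nw)$.
\end{enumerate}
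\end{lem}

Let $\sigma$ be the pushforward of $w^2\varrho\,d\lambda$ under $\ve$. It is symmetric and has Gaussian tails, and
\begin{equation}\label{eq:gammasigma}
\gamma=2\int_\R|v|\,\sigma(dv)=4\int_0^\infty v\,\sigma(dv).
\end{equation}
The next proposition, proved in Section \ref{sec:modes}, is the form of linearized generalized hydrodynamics that we need.

\begin{prop}\label{prop:modes}
There exist charges $\se_0,\se_1,\ldots$ such that $\se_0=(\lambda,0)$ is the momentum and, for all $m,l\ge0$,
\[
\check\se_m=(-1)^{m+1}\se_m,\qquad\bP\jj[\se_m]=\kk[\se_{m+1}],\qquad\big\langle\kk[\se_m],\kk[\se_l]\big\rangle=\int_\R v^{m+l}\sigma(dv).
\]
\end{prop}

Polynomials are dense in $L^2(\sigma)$, so $v^m\mapsto\kk[\se_m]$ extends to an isometry $\iota:L^2(\sigma)\to\cH$.

\subsection{The reflected lattice}\label{subsec:reflect}

We now adopt Assumption \ref{ass:time}.

\begin{definition}
The \emph{reflected lattice} is given by
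\[
\widetilde b_0=0,\qquad\widetilde b_{\pm i}=\pm b_i\quad(i\ge1),\qquad\widetilde r_i=\widetilde r_{-1-i}=r_i\quad(i\ge0).
\]
For $G\in\cA$, let $\widetilde G_x(t)$ be the value of $G_x$ on the reflected lattice at time $t$. The notation $\overline G$ continues to refer to the homogeneous lattice.
\end{definition}

A \emph{profile} is a finite sum $\sF(y)=\sum_m\phi_m(y)\ff_m$, where the $\phi_m$ are Schwartz functions and the $\ff_m$ are charges. We associate with it the function
\[
\sF^\sharp(y)=\kk\big[\sF(y)+\check\sF(-y)\big],\qquad\sF^\sharp\in L^2(\R_{>0};\cH).
\]
If the $\ff_m$ are polynomial, we call $\sF$ polynomial and define the fluctuation field
\[
\Xi_s(\sF)=T^{-1/2}\sum_m\sum_{x\in\Z}\phi_m(x/T)\big(\widetilde\kk_x[\ff_m](Ts)-\overline\kk[\ff_m]\big).
\]
In a \emph{time dependent} profile, each $\phi_m$ is a smooth map from $s\in[0,t]$ to the Schwartz space. The following three results are proved in Section \ref{sec:reflect}.

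\begin{lem}\label{lem:clt}
For polynomial profiles $\sF$, the variables $\Xi_0(\sF)$ depend only on $(r_i(0),b_{i+1}(0))_{i\ge0}$. As $M\to\infty$, they converge jointly in law to centered Gaussians, whose covariances are the inner products of the $\sF^\sharp$.
\end{lem}

\begin{lem}\label{lem:holder}
If $|t-s|\le1$, then $\|X_M(t)-X_M(s)\|_4+\|I(t)-I(s)\|_4\le C|t-s|^{1/2}$.
\end{lem}

\begin{prop}\label{prop:balance}
For any time dependent polynomial profile $\sF(s,y)$ on $[0,t]$,
\begin{multline}\label{eq:balance}
\limsup_{M\to\infty}\Big\|\Xi_t(\sF(t))-\Xi_0(\sF(0))-2\int_0^t\big\langle\jj[\sF(s,0)],\kk[\se_0]\big\rangle\,dX_M(s)\Big\|_2\\
\le\sqrt2\int_0^t\big\|\kk[\partial_s\sF]+\bP\jj[\partial_y\sF]\big\|_{L^2(\R;\cH)}\,ds .
\end{multline}
\end{prop}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:force}}\label{subsec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:force}]
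Abbreviate $X=X_M$, and set
\[
Z_\pm(t)=I_\pm(t)\mp\frac\gamma2\big(X(t)-X(0)\big),\qquad\text{so that}\qquad\sqrt{2\gamma}\,B_M=Z_--Z_+ .
\]
Fix $t>0$ and $\varepsilon\in(0,1/2)$. Let $\chi$ be a smooth nondecreasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set $\phi(y)=\chi(y/\varepsilon)-\chi(\varepsilon y)$.

\smallskip
\emph{Step 1: The impulse is a change of momentum.} With $\psi(y)=1-\chi(\varepsilon y)$, we have
\[
\partial_t\sum_{x\ge1}\psi\Big(\frac xT\Big)b_x=a_0^2-\theta+\sum_{x\ge1}\Big(\psi\Big(\frac{x+1}T\Big)-\psi\Big(\frac xT\Big)\Big)(a_x^2-\theta).
\]
By stationarity and independence, the last sum has $L^2$ norm at most $C(\varepsilon/T)^{1/2}$ at each time. Moreover, $|\psi-\phi|\le\1_{[0,2\varepsilon]}$ on $\R_{\ge0}$. Integrating over $[0,Tt]$ therefore gives
\begin{equation}\label{eq:step1}
\big\|I_+(t)-\Xi_t(\phi\se_0)+\Xi_0(\phi\se_0)\big\|_2\le C\varepsilon^{1/2}.
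\end{equation}

\emph{Step 2: Transport back to time zero.} The function $\Phi(s,y,v)=\phi(y+v(t-s))$ solves $\partial_s\Phi+v\partial_y\Phi=0$. As a map with values in $L^2((1+v^2)\sigma)$, it is smooth in $s$ and Schwartz in $y$. Let $\Phi_D=\sum_{m\le D}\phi_m(s,y)v^m$ be its orthogonal projection in this space onto the polynomials of degree at most $D$, and set $\sF_D=\sum_{m\le D}\phi_m\se_m$. Then $\sF_D(t)=\phi\se_0$, and Proposition \ref{prop:modes} gives
\begin{align*}
\kk[\partial_s\sF_D]+\bP\jj[\partial_y\sF_D]&=\iota(\partial_s\Phi_D+v\partial_y\Phi_D),\\
\big\langle\jj[\sF_D(s,0)],\kk[\se_0]\big\rangle&=\int v\,\Phi_D(s,0,v)\,\sigma(dv),\\
\sF_D(0)^\sharp(y)&=\iota\big(\Phi_D(0,y,v)-\Phi_D(0,-y,-v)\big).
\end{align*}
The projections commute with $\partial_s$ and $\partial_y$, and they converge strongly to the identity as $D\to\infty$. By dominated convergence, the right side of \eqref{eq:balance} for $\sF_D$ tends to $0$, and the second line above converges in $W^{1,1}([0,t])$ to
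\[
\kappa(s)=\int v\,\phi\big(v(t-s)\big)\,\sigma(dv).
\]
Also, $\|\int_0^t\zeta\,dX\|_2\le C\|\zeta\|_{W^{1,1}}$ for any deterministic $\zeta$, by Lemma \ref{lem:holder} and integration by parts. Take $D$ large, and then replace $\se_1,\ldots,\se_D$ by sufficiently close polynomial charges. Proposition \ref{prop:balance} applies to the resulting profile $\sF$. So, the polynomial profile $\sG_{t,\varepsilon}=\sF(0)-\phi\se_0$ satisfies
\begin{equation}\label{eq:step2}
\limsup_{M\to\infty}\Big\|\Xi_t(\phi\se_0)-\Xi_0(\phi\se_0)-\Xi_0(\sG_{t,\varepsilon})-2\int_0^t\kappa\,dX\Big\|_2\le\varepsilon,
\end{equation}
and $\sG_{t,\varepsilon}^\sharp$ is within $\varepsilon$ of $\iota(\Theta(y,v)-\Theta(-y,-v))$, where $\Theta(y,v)=\phi(y+vt)-\phi(y)$. For each $v$, the distance in $L^2(dy)$ from $\Theta$ to $\1_{y+vt>0}-\1_{y>0}$ is at most $C\varepsilon^{1/2}(1+|v|)$. Hence, in $L^2(\R_{>0};\cH)$,
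\begin{equation}\label{eq:noise}
\lim_{\varepsilon\to0}\sG_{t,\varepsilon}^\sharp=\iota(-2\cdot\1_{y<-vt}).
\end{equation}

\emph{Step 3: The friction.} Only $v>0$ contributes to $\kappa$. For such $v$,
\[
\int_0^t\phi\big(v(t-s)\big)\,dX(s)=\int_0^\infty\phi'(y)\Big(X\big((t-y/v)_+\big)-X(0)\Big)\,dy .
\]
Here $\phi'$ is a probability density on $[\varepsilon,2\varepsilon]$ minus one on $[1/\varepsilon,2/\varepsilon]$. By Lemma \ref{lem:holder}, the right side differs from $X(t)-X(0)$ in $L^2$ by at most $C\min(1,\varepsilon/v)^{1/2}+C\cdot\1_{vt>1/\varepsilon}$. By \eqref{eq:gammasigma} and dominated convergence, $2\int_0^t\kappa\,dX-\frac\gamma2(X(t)-X(0))$ tends to $0$ in $L^2$ as $\varepsilon\to0$, uniformly in $M$. Together with \eqref{eq:step1} and \eqref{eq:step2}, this gives
\begin{equation}\label{eq:step3}
\lim_{\varepsilon\to0}\limsup_{M\to\infty}\big\|Z_+(t)-\Xi_0(\sG_{t,\varepsilon})\big\|_2=0 .
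\end{equation}

\emph{Step 4: The noise.} By \eqref{eq:gammasigma}, the limits \eqref{eq:noise} for two times $t,t'$ have inner product $\gamma\min(t,t')$. So, by \eqref{eq:step3} and Lemma \ref{lem:clt}, the finite dimensional marginals of $Z_+$ converge to those of a Brownian motion of variance $\gamma$.

The symmetry $q_i\mapsto-q_{-i}$ preserves our assumptions, with $U(x)$ replaced by $U(-x)$, and exchanges $Z_+$ with $Z_-$. Thus the same holds for $Z_-$, whose approximations in \eqref{eq:step3} depend only on $(r_i(0),b_i(0))_{i\le-1}$. These approximations, those of $Z_+$, and the pair $(X_M(0),Y_M(0))$ are mutually independent. This proves the theorem for finite dimensional marginals. Tightness of $B_M$ follows from Lemma \ref{lem:holder} and Kolmogorov's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:dyn}, we have $\partial_tX_M=(T/M)^{1/2}Y_M$ and
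\begin{equation}\label{eq:newton}
(M/T)^{1/2}\big(Y_M(t)-Y_M(0)\big)=I(t)-\int_0^tU'(X_M(s))\,ds .
\end{equation}
If $T=M$, then $(X_M,Y_M)$ therefore solves the first system in the theorem exactly, with $B_M$ in place of $B$. Since $U'$ is Lipschitz, the solution is a continuous function of the initial data and the driving path. The first statement thus follows from Theorem \ref{thm:force}.

If $T/M\to\infty$, then the left side of \eqref{eq:newton} tends to $0$ in $L^2$ for each $t$, and the right side is tight by Lemma \ref{lem:holder}. So both tend to $0$ locally uniformly, in probability. Then $X_M$ solves the second equation with driving path $B_M+o(1)$, and we conclude in the same way.
\end{proof}

\section{Preliminaries}

\subsection{Propagation bounds}\label{subsec:speed}

The arguments in this subsection follow those of Lanford--Lebowitz--Lieb \cite{LLL77}.

\begin{lem}\label{lem:speed}
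Suppose that $(a,b)$ and $(a',b')$ solve \eqref{eq:hom} at the sites $|i-x|\le2d$ for times $|s|\le t$, and agree there at time $0$. Suppose also that their entries at the sites $|i-x|\le2d+1$ are bounded by $R$ at these times. If $d\ge30Rt$, then their entries at the sites $|i-x|\le d$ differ by at most $2Re^{-d}$ for $|s|\le t$.
\end{lem}

\begin{proof}
Let $\delta_k(s)$ be the largest difference of entries at the sites $|i-x|\le k$. For $k\le2d$, \eqref{eq:hom} gives $\delta_k(s)\le4R|\int_0^s\delta_{k+1}|$. Iterating, $\delta_d\le2R(4Rt)^d/d!\le2Re^{-d}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exist}]
Write \eqref{eq:dyn} in the variables $(r_i,b_i)$ and $q_0$, and impose periodic boundary conditions on $|i|\le N$. This system preserves Lebesgue measure and the function $\sum_i(m_ib_i^2/2+e^{-r_i}+\theta r_i)+U(T^{-1/2}q_0)$. Its solutions are therefore global and stationary. Bounding the supremum over each unit time interval by the initial value plus the integral of the absolute derivative, we obtain for all $p\ge1$ that
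\begin{equation}\label{eq:sup}
\Big\|\sup_{|s|\le t}\big(a_i(s)+|b_i(s)|\big)\Big\|_p\le C_p(1+t)^{1/p},
\end{equation}
uniformly in $i,N,M,T$. Lemma \ref{lem:speed} also holds for \eqref{eq:dyn}, with $30$ replaced by a constant depending on $U$ and $2R$ by $2R(1+t)$, provided $R\ge1$; one includes $|q_0-q_0'|$ among the differences at site $0$. Apply it to the systems of sizes $N$ and $N+1$, with $x=0$, $d=\lfloor N/3\rfloor$, and $R=N^{1/2}$. By \eqref{eq:sup} and the Borel--Cantelli lemma, the solutions converge almost surely as $N\to\infty$. The limit solves \eqref{eq:dyn}, is stationary, and satisfies \eqref{eq:sup}, which implies the growth bound. The same lemma with $R=O(d^{1/2})$ and $d\to\infty$ gives uniqueness.
\end{proof}

\begin{cor}\label{cor:local}
Fix $G\in\cA$ and $A>0$. Couple the homogeneous lattice with a process $(a',b')$ that is either another copy of it or the reflected lattice. Suppose that, at the sites $|i-x|\le2d$, both solve \eqref{eq:hom} and they agree at time $0$. Then the corresponding values of $G_x$ satisfy $\|G_x(s)-G'_x(s)\|_2\le Cd^{-A}$ for $|s|\le d^{0.99}$.
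\end{cor}

\begin{proof}
By \eqref{eq:sup}, Lemma \ref{lem:speed} applies with $R=d^{1/200}$, outside of an event whose probability decays faster than any power of $d$. It also controls $r_i-r_i'$, since $\partial_tr_i=b_{i+1}-b_i$. All variables have bounded moments, so H\"older's inequality completes the proof.
\end{proof}

Resampling the initial data at the sites $|i|>2d$, we deduce for $G\in\cA$ that
\begin{equation}\label{eq:cond}
\big\|G(s)-\E\big[G(s)\,\big|\,(a_i(0),b_i(0))_{|i|\le2d}\big]\big\|_2\le Cd^{-A},\qquad|s|\le d^{0.99}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:group}]
The first statement follows from \eqref{eq:cond}. By uniqueness, the homogeneous dynamics is a flow commuting with translations. By stationarity, $G\mapsto G(t)$ then extends from $\cA$ to an isometry $\cU_t$ of $\cH$. For $G,G'\in\cA$, we also have $\|G(s+t)-G'(t)\|_\cH=\|G(s)-G'\|_\cH$. Letting $G'$ tend to $G(s)$ gives $\cU_t\cU_s=\cU_{s+t}$. Finally, \eqref{eq:summable} and Fubini's theorem give $\langle G(t)-G,G'\rangle=\int_0^t\langle\cU_s\dot G,G'\rangle\,ds$. This implies strong continuity and the integral formula.
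\end{proof}

\subsection{Nonpolynomial charges}

For a finite Lax matrix, the maps $f\mapsto\kk_x[f]$ and $f\mapsto\jj_x[f]$ are given by measures $\kk_x(d\lambda)$ and $\jj_x(d\lambda)$ on its spectrum, of total variation at most $1$ and $a_x$. For a function $K$ of two variables, set
\[
\oo_x[K]=\iint K(\lambda,\mu)\,\jj_x(d\lambda)\,(\kk_x+\kk_{x+1})(d\mu).
\]
For polynomial $K$, this also defines an element of $\cA$. If $G$ is one of $f(\bL)_{00}$, $f(\bL)_{01}$, or $\oo[f]$, let $G^J$ be its value when $\bL$ is replaced by $\bL^J$.

\begin{lem}\label{lem:extend}
The following three statements hold.
\begin{enumerate}
\item If the $C^{7/8}([-R,R]^k)$ norm of $f$ grows at most polynomially in $R$, then $f\in\cB_k$.
\item If $J\supseteq[-d,d]$ is a finite interval and $R\ge\max(1,\|\bL^J\|)$, then
\begin{equation}\label{eq:jackson}
\big|G^J-G^{[-d,d]}\big|\le CR^2d^{-3/4}\|f\|_{C^{3/4}([-R,R]^k)}.
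\end{equation}
\item For $f\in\cB_k$, the $G^{[-d,d]}$ converge in $\|\cdot\|_{\ql}$, along powers of two, to an observable $G$ with $\|G\|_{\ql}\le C\|f\|_*$. The same holds after multiplication by a fixed element of $\cA$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first statement, cutting off and mollifying reduces us to smooth, compactly supported $f$. Fourier inversion further reduces us to sines and cosines, whose Taylor series converge under $\|\cdot\|_*$.

The left side of \eqref{eq:jackson} vanishes if $f$ is a polynomial of degree less than $d$ in each variable. By Jackson's theorem, any $f$ is within $C(R/d)^{3/4}\|f\|_{C^{3/4}}$ of such a polynomial on $[-R,R]^k$. This gives the second statement.

Apply it with $J=[-2d,2d]$ and $R=1+3\max_{i\in J}(a_i+|b_i|)$. Since the entries have Gaussian tails, $\|R^2e^{R^{3/2}}\|_4\le Cd^{1/12}$. Hence $\|G^{[-2d,2d]}-G^{[-d,d]}\|_4\le Cd^{-2/3}\|f\|_*$, which implies the third statement.
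\end{proof}

\subsection{Eigenvalue separation}

The next lemma is a version of \cite[Lemma 3.18]{Agg25a}.

\begin{lem}\label{lem:gap}
For the homogeneous lattice, the probability that $\bL^{[1,N]}$ has two eigenvalues within distance $\eta$ is at most $N^3\eta$.
\end{lem}

\begin{proof}
On this event, choose a site $x$ where the unit eigenvector of one of the two eigenvalues has square at least $1/N$. By interlacing, the matrix obtained by deleting row and column $x$ has an eigenvalue $\mu$ with $\kk_x([\mu-\eta,\mu+\eta])\ge1/N$. There are fewer than $N^2$ pairs $(x,\mu)$, and $\mu$ does not depend on $b_x$. The spectral averaging formula \cite{SW86} states that $\int_\R\kk_x(J)\,db_x=|J|$ for any interval $J$. Thus $\E\,\kk_x([\mu-\eta,\mu+\eta])\le2\eta/\sqrt{2\pi}\le\eta$, and the lemma follows from Markov's inequality.
\end{proof}

\section{The averaged scattering relation}

Throughout this section, fix $g\in\cC$ and set
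\begin{equation}\label{eq:W}
K(\lambda,\mu)=\big(g(\lambda)-g(\mu)\big)\log|\lambda-\mu|,\qquad W_x=b_x\kk_x[g]+r_x\jj_x[g]+\oo_x[K]-\kk_x[\lambda g].
\end{equation}
By Lemma \ref{lem:extend}, we have $K\in\cB_2$, and $W=W_0$ is quasilocal. Our goal is to show that $\bP W=0$.

\subsection{A deterministic estimate}

The \emph{open lattice} on $[1,N]$ is the solution of \eqref{eq:hom} in which all entries of $\bL$ outside of $\bL^{[1,N]}$ vanish. For it, the terms of $W_N$ involving $\jj_N$ are $0$.

\begin{prop}\label{prop:scat}
Consider the open lattice on $[1,N]$, with arbitrary initial data satisfying $a_1,\ldots,a_{N-1}>0$. Let $R\ge2$ bound the absolute values of its eigenvalues $\lambda_1>\cdots>\lambda_N$, and let $\eta\in(0,1/N]$ be at most their smallest gap. There is an absolute constant $C$ such that, for all $t$,
\[
\Big|\int_0^t\sum_{x=1}^NW_x(s)\,ds\Big|\le C\,\mathcal E,\qquad\text{where}\quad\mathcal E=\|g\|_{C^1([-R,R])}\,N\log(R/\eta).
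\]
\end{prop}

\begin{proof}
Write $\bL=\bL^{[1,N]}$, and let $u_k$ be its unit eigenvectors, which solve $\partial_tu_k=\mathbf Bu_k$. Let $p$, $p_x^-$, and $p_x^+$ be the characteristic polynomials of $\bL$, $\bL^{[1,x-1]}$, and $\bL^{[x+1,N]}$. Since $\partial_tu_k(1)=-\frac12a_1u_k(2)=\frac12(b_1-\lambda_k)u_k(1)$, the quantity $\mathcal X_k=q_1-\log u_k(1)^2$ satisfies $\partial_t\mathcal X_k=\lambda_k$. The three-term recurrence gives $u_k(x)=u_k(1)p_x^-(\lambda_k)/(a_1\cdots a_{x-1})$. Hence, as stated in \eqref{eq:thouless},
\begin{equation}\label{eq:X}
\mathcal X_k=q_x+2\log|p_x^-(\lambda_k)|-\log u_k(x)^2\qquad\text{if }u_k(x)\ne0 .
\end{equation}

\emph{Step 1: Regularizing the logarithm.} Cramer's rule gives $(z-\bL)^{-1}_{xx}=p_x^-(z)p_x^+(z)/p(z)$, and taking residues gives $u_k(x)^2=p_x^-(\lambda_k)p_x^+(\lambda_k)/p'(\lambda_k)$. At $z=\lambda_k+\mathrm i\eta$, the resolvent has norm at most $1/\eta$. Therefore,
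\[
\frac{|p_x^-(z)|}{|p_x^-(\lambda_k)|}\cdot\frac{|p_x^+(z)|}{|p_x^+(\lambda_k)|}\le\frac1{u_k(x)^2}\prod_{j\ne k}\Big(1+\frac{\eta^2}{(\lambda_k-\lambda_j)^2}\Big)^{1/2}\le\frac{\prod_{m\ge1}(1+m^{-2})}{u_k(x)^2}\le\frac4{u_k(x)^2}.
\]
Both ratios on the left are at least $1$, because $p_x^\pm$ have real roots. Thus
\begin{equation}\label{eq:reg}
0\le\log|p_x^-(\lambda_k+\mathrm i\eta)|-\log|p_x^-(\lambda_k)|\le\log\big(4/u_k(x)^2\big).
\end{equation}

\emph{Step 2: Replacing the minor.} For $\tau>0$ and $z=\lambda_k+\mathrm i\tau$, set
\[
\Delta(\tau)=\log|p_x^-(z)|-\sum_{y<x}\int\log|z-\mu|\,\kk_y(d\mu).
\]
Then $|\Delta'(\tau)|$ is at most the absolute value of the trace of $(z-\bL^{[1,x-1]})^{-1}-((z-\bL)^{-1})^{[1,x-1]}$. By the resolvent identity, this matrix has rank at most one and norm at most $\min(2/\tau,R/\tau^2)$. Since $\Delta(\tau)\to0$ as $\tau\to\infty$, it follows that $|\Delta(\eta)|\le C\log(R/\eta)$. Setting $\ell(s)=\log|s+\mathrm i\eta|$ and using \eqref{eq:X} and \eqref{eq:reg}, we obtain
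\begin{equation}\label{eq:pointwise}
\Big|\mathcal X_k-q_x-2\sum_{y<x}\int\ell(\lambda_k-\mu)\,\kk_y(d\mu)\Big|\le-3\log u_k(x)^2+C\log(R/\eta).
\end{equation}

\emph{Step 3: Averaging.} Sum the differences in \eqref{eq:pointwise} over $k$ and $x$, with the weights $g(\lambda_k)u_k(x)^2$. Since $-\sum_xu_k(x)^2\log u_k(x)^2\le\log N$, this gives
\[
\sum_kg(\lambda_k)\mathcal X_k=\sum_xq_x\kk_x[g]+\sum_{y<x}\iint2g(\lambda)\ell(\lambda-\mu)\,\kk_x(d\lambda)\,\kk_y(d\mu)+O(\mathcal E).
\]
Decompose the kernel into its symmetric part $S=(g(\lambda)+g(\mu))\ell(\lambda-\mu)$ and its antisymmetric part $(g(\lambda)-g(\mu))\ell(\lambda-\mu)$. The first contributes
\[
\frac12\sum_{j,k}S(\lambda_j,\lambda_k)-\frac12\sum_x\iint S\,d\kk_x\,d\kk_x,
\]
which is a conserved quantity plus $O(\mathcal E)$. The second differs from $K$ by at most $\eta\|g\|_{C^1([-R,R])}$, and $N^2\eta\le N$. Since $\partial_t\mathcal X_k=\lambda_k$, we conclude that
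\[
\mathcal Y=\sum_xq_x\kk_x[g]+\sum_{y<x}\iint K(\lambda,\mu)\,\kk_x(d\lambda)\,\kk_y(d\mu)
\]
satisfies
\begin{equation}\label{eq:Y}
\mathcal Y(t)-\mathcal Y(0)=t\sum_k\lambda_kg(\lambda_k)+O(\mathcal E)=\int_0^t\sum_x\kk_x[\lambda g]\,ds+O(\mathcal E).
\end{equation}
By \eqref{eq:cons} and $\jj_0=\jj_N=0$, we have $\partial_t\sum_{x>y}\kk_x=\jj_y$ and $\partial_t\sum_{y<x}\kk_y=-\jj_{x-1}$. Summation by parts and the antisymmetry of $K$ then give $\partial_t\mathcal Y=\sum_x(b_x\kk_x[g]+r_x\jj_x[g]+\oo_x[K])$. With \eqref{eq:Y}, this proves the proposition.
\end{proof}

\subsection{Passage to the infinite lattice}

\begin{prop}\label{prop:PW}
We have $\bP W=0$.
\end{prop}

\begin{proof}
Fix $G\in\cA$; it suffices to show that $\langle W,\bP G\rangle=0$. Let $d$ be a large power of two, and set $N=\lceil d^{5/4}\rceil$ and $t=N^{3/4}\le d^{0.99}$. Define $W_x^d$ by replacing $\bL$ in $W_x$ with $\bL^{[x-d,x+d]}$. By Lemma \ref{lem:extend}, $W^d\to W$ in $\cH$. We call a quantity \emph{negligible} if it decays faster than any power of $N$.

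If the entries of two Lax matrices are bounded by $N$ and differ by at most $\delta\le1$ on $[x-d,x+d]$, then their values of $W_x^d$ differ by at most $N^C\delta^{1/2}$. This follows from the H\"older continuity of $a\log a$ and the inequality $\|f(\bL)-f(\bL')\|_{\mathrm{HS}}\le\|f\|_{\mathrm{Lip}}\|\bL-\bL'\|_{\mathrm{HS}}$, applied in the case of $\oo_x$ to a mollification of $K$ in one variable at a time.

We start every open lattice below from the corresponding block of the initial Lax matrix of the homogeneous lattice. For $x\in[1,N]$, define
\[
\mathcal Z_x=\frac1t\int_0^tW_x^d(s)\,ds,\qquad\text{evaluated on the open lattice on }[x-3d,x+3d]\cap[1,N].
\]
Since the norm of its Lax matrix is conserved, $\|\mathcal Z_x\|_4\le N^C$.

Fix a small $\varepsilon>0$. Let $\mathsf E$ be the event that the entries of the homogeneous lattice are bounded by $N^\varepsilon$ on $[0,N+1]\times[0,t]$, and that the eigenvalue gaps of $\bL^{[1,N]}(0)$ are at least $e^{-(\log N)^2}$. Its complement has negligible probability, by \eqref{eq:sup} and Lemma \ref{lem:gap}. On $\mathsf E$, the Lax matrices of all our open lattices have norm at most $3N^\varepsilon$. So, by Lemma \ref{lem:speed}, $\mathcal Z_x$ changes negligibly if it is instead evaluated on the open lattice on $[1,N]$. For $x\in[N/4,3N/4]$, the same is true if it is evaluated on the homogeneous lattice.

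The first of these comparisons, with Proposition \ref{prop:scat} and \eqref{eq:jackson}, shows on $\mathsf E$ that
\[
\Big|\sum_{x=1}^N\mathcal Z_x\Big|\le N^{C\varepsilon}\big(N/t+Nd^{-3/4}\big)\le N^{9/20},
\]
provided that $\varepsilon$ is small and $N$ is large. Set $J=[N/3,2N/3]\cap\Z$. Since $\sum_{y\in J}G_y$ has variance $O(N)$, we deduce that
\begin{equation}\label{eq:cov}
\Big|\sum_{y\in J}\sum_{x=1}^N\Cov(\mathcal Z_x,G_y)\Big|\le CN^{19/20}.
\end{equation}
The terms with $|x-y|>4d$ vanish by independence. By the second comparison and stationarity, each remaining term equals $t^{-1}\int_0^t\Cov(W_x^d,G_y(-s))\,ds$ up to a negligible error. By \eqref{eq:cond}, the sum of the latter expression over all $x\in\Z$ with $|x-y|>4d$ is negligible. Dividing \eqref{eq:cov} by $|J|$ therefore gives
\[
\Big|\Big\langle W^d,\frac1t\int_0^t\cU_{-s}G\,ds\Big\rangle\Big|\le CN^{-1/20}.
\]
Letting $d\to\infty$ yields $\langle W,\bP G\rangle=0$.
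\end{proof}

\section{Proof of Proposition \ref{prop:modes}}\label{sec:modes}

We first linearize $W$. The next lemma adapts the argument of \cite{Zam04} to $\cH$.

\begin{lem}\label{lem:factor}
Let $(\kk,\jj)$ and $(\kk',\jj')$ be the densities and currents of two polynomial charges. Then
\begin{align}
\langle\jj,\kk'\rangle&=\langle\kk,\jj'\rangle,\label{eq:sym}\\
\bP(\jj_0\kk_0'-\kk_1\jj_0')&=\bP\big(\overline{\kk'}\,\jj+\overline\jj\,\kk'-\overline{\jj'}\,\kk-\overline\kk\,\jj'\big).\label{eq:factor}
\end{align}
\end{lem}

\begin{proof}
Subtracting constants preserves \eqref{eq:cons}, so we may assume that all four observables are centered. Set $\omega^d=\jj_d\kk_0'-\kk_{d+1}\jj_0'$ for $d\in\Z$. By \eqref{eq:cons},
\[
\partial_t(\kk_d\kk_0')=\omega^{d-1}-\omega^d+(\kk_d\jj'_{-1}-\kk_{d+1}\jj_0').
\]
The last term is a difference of translates. Hence $\E\,\omega^d$ and $\bP\omega^d$ do not depend on $d$. For large $d$, independence gives $\E\,\omega^d=0$. So this holds for all $d$, and summing over $d$ gives \eqref{eq:sym}.

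For large $d$, independence also shows that $\Cov(\omega^d_x,\omega^d)$ vanishes unless $|x|\le C$, so $\omega^d$ is bounded in $\cH$. Likewise, $\langle\omega^d,G\rangle=0$ for any fixed $G\in\cA$ once $d$ is large. Thus $\omega^d\to0$ weakly, and $\bP\omega^0=0$. This is \eqref{eq:factor}.
\end{proof}

By continuity, \eqref{eq:sym} holds for all charges. Gaussian integration by parts gives, for any polynomial charge,
\begin{equation}\label{eq:ibp}
\big\langle\kk[(f,c)],\kk[\lambda]\big\rangle=\overline\kk[f']=-\int f\varrho',\qquad\big\langle\jj[(f,c)],\kk[\lambda]\big\rangle=\overline\jj[f']-c .
\end{equation}
The following formula, and its derivation from \eqref{eq:sym}, are due to Spohn \cite{Spo20c}.

\begin{lem}\label{lem:current}
For every polynomial $f$, we have $\overline\jj[f]=\int f\,nw$.
\end{lem}

\begin{proof}
The density of $r_i$ is proportional to $\exp(-\theta r-e^{-r})$. So, by \eqref{eq:sym} and \eqref{eq:ibp},
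\[
\partial_\theta\,\overline\jj[f]=-\langle\jj[f],r_0\rangle=\langle\kk[f],b_1\rangle=\int f'\varrho=\partial_\theta\int f'n .
\]
Both $\overline\jj[f]$ and $\int f'n=\int f\,nw$ tend to $0$ as $\theta\to0$. Indeed, $\jj[f]$ is divisible by $a_0$, and $n$ decreases to $0$ pointwise.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:modes}]
For a function $\nu$, write $(K\nu)(\lambda)=\int K(\lambda,\mu)\nu(\mu)\,d\mu$. If $K=\sum c_{ml}\lambda^m\mu^l$ is an antisymmetric polynomial, then
\[
\oo[K]=\sum c_{ml}\big(\jj_0[\lambda^m]\,\kk_0[\lambda^l]-\kk_1[\lambda^m]\,\jj_0[\lambda^l]\big).
\]
So \eqref{eq:factor}, with Lemmas \ref{lem:dos} and \ref{lem:current}, gives
\[
\bP\oo[K]=2\bP\jj[K\varrho]-2\kk[K(nw)].
\]
Applying \eqref{eq:factor} to the charges $(g,0)$ and $(0,1)$ similarly gives, for polynomial $g$,
\[
\bP\big(r_0\jj_0[g]+b_1\kk_1[g]\big)=\alpha\bP\jj[g]+r_0\int g\,nw+b_0\int g\varrho .
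\]
By Lemma \ref{lem:extend} and the Gaussian decay of $\varrho$ and $nw$, both identities extend by continuity to the $g\in\cC$ and $K$ of \eqref{eq:W}. Proposition \ref{prop:PW} then states that
\begin{equation}\label{eq:linear}
\bP\jj\Big[\Big(2K\varrho+\alpha g,\,-\int g\varrho\Big)\Big]=\kk\Big[\Big(2K(nw)+\lambda g,\,-\int g\,nw\Big)\Big].
\end{equation}

For $h\in\cC$, define the charge
\[
\mathsf N[h]=\Big(h-\bT(nh),\,-\int nh\Big),
\]
whose first component lies in $\cC$. We have $2K\nu=g\,\bT\nu-\bT(g\nu)$. By the third part of Lemma \ref{lem:dos}, the two charges in \eqref{eq:linear} are therefore $\mathsf N[g\varrho/n]$ and $\mathsf N[gw]$. Taking $g=hn/\varrho\in\cC$, we obtain
\begin{equation}\label{eq:mode}
\bP\jj[\mathsf N[h]]=\kk[\mathsf N[\ve h]],\qquad h\in\cC .
\end{equation}

Set $\se_m=\mathsf N[(\ve)^mw]$. Since $w$ and $\ve$ are odd, $\check\se_m=(-1)^{m+1}\se_m$. Lemma \ref{lem:dos} gives $\se_0=(\lambda,0)$, and \eqref{eq:mode} gives $\bP\jj[\se_m]=\kk[\se_{m+1}]$. Since $\bP$ fixes densities, \eqref{eq:sym} now shows that $\langle\kk[\se_{m+1}],\kk[\se_l]\rangle=\langle\kk[\se_m],\kk[\se_{l+1}]\rangle$. It thus suffices to compute the inner products with $l=0$.

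Differentiating $\varrho/n=\alpha+\bT\varrho$ gives $n\bT\varrho'-\varrho'=w\varrho$. So, by \eqref{eq:ibp} (extended by continuity) and the symmetry of $\bT$,
\[
\big\langle\kk[\mathsf N[h]],\kk[\se_0]\big\rangle=\int h\,(n\bT\varrho'-\varrho')=\int h\,w\varrho .
\]
For $h=(\ve)^mw$, this equals $\int v^m\sigma(dv)$.
\end{proof}

\section{Estimates for the reflected lattice}\label{sec:reflect}

Throughout this section, we adopt Assumption \ref{ass:time}. At any fixed time, the restrictions of the reflected lattice to $i\ge1$ and to $i\le-1$ each have the law of the homogeneous lattice. So, for $G\in\cA$, the $\widetilde G_x-\overline G$ are centered and finitely dependent on each side of the origin, with boundedly many exceptions. Hence
\begin{equation}\label{eq:l2}
\Big\|\sum_xc_x\big(\widetilde G_x(t)-\overline G\big)\Big\|_4\le C\Big(\sum_xc_x^2\Big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:clt}]
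Conjugation by $u(i)\mapsto(-1)^iu(-i)$ sends $\widetilde\bL$ to $-\widetilde\bL$. Thus, for a polynomial charge $\ff=(f,c)$ and all large $x$, we have $\widetilde\kk_x[\ff]=\kk_x[\ff]$ and $\widetilde\kk_{-x}[\ff]=\kk_x[\check\ff]+c(r_{x-1}-r_x)$. The last term vanishes in $\cH$. The lemma now follows from the central limit theorem for finitely dependent sequences.
\end{proof}

\subsection{The source at the origin}

The reflected lattice solves \eqref{eq:hom}, except that $\partial_t\widetilde r_0$ and $\partial_t\widetilde r_{-1}$ each contain the additional term $-V$. Therefore, for a polynomial charge $\ff=(f,c)$,
\begin{equation}\label{eq:source}
\partial_t\widetilde\kk_x[\ff]=\widetilde\jj_{x-1}[\ff]-\widetilde\jj_x[\ff]+V\,\mathfrak s_x[\ff],
\end{equation}
where $\mathfrak s_x[\ff]$ is $-(\partial_{r_0}+\partial_{r_{-1}})\kk_x[\ff]$, evaluated on the reflected lattice. It has bounded moments and vanishes for all but boundedly many $x$. Since $-\partial_{r_i}\sum_xf(\bL)_{xx}=a_if'(\bL)_{i,i+1}$, we have
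\begin{equation}\label{eq:total}
\sum_x\mathfrak s_x[\ff]=\widetilde\jj_0[f']+\widetilde\jj_{-1}[f']-2c .
\end{equation}

\begin{lem}\label{lem:young}
Fix a polynomial $f$ and $x\in\Z$, and set $\mathcal J(t)=\int_0^t(\widetilde\jj_x[f]-\overline\jj[f])\,ds$. Then
\begin{align}
\|\mathcal J(t)\|_4&\le Ct^{1/2},&&0\le t\le M,\label{eq:J}\\
M\|V(t)-V(0)\|_4&\le Ct^{1/2},&&t\ge0,\label{eq:V}\\
\Big\|\int_0^tV\,d\mathcal J\Big\|_2&\le C(1+t/M)\log M,&&t\ge0.\label{eq:VJ}
\end{align}
\end{lem}

\begin{proof}
The bound \eqref{eq:J} is immediate for $t\le1$. Otherwise, set $\ell=\lceil t\rceil$. By \eqref{eq:source},
\[
\widetilde\jj_x=\frac1\ell\sum_{i=1}^\ell\widetilde\jj_{x+i}+\sum_{i=1}^\ell\Big(1-\frac{i-1}\ell\Big)\big(\partial_t\widetilde\kk_{x+i}-V\mathfrak s_{x+i}\big).
\]
Integrating and using \eqref{eq:l2} gives $\|\mathcal J(t)\|_4\le C(t\ell^{-1/2}+\ell^{1/2}+tM^{-1/2})$, which implies \eqref{eq:J}.

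Since $a_0^2=\widetilde\jj_0[\lambda]$, the bound \eqref{eq:J} applies to the integral of $a_0^2-\theta$, and by symmetry to that of $a_{-1}^2-\theta$. The external force contributes at most $CtT^{-1/2}$ to the left side of \eqref{eq:V}. This proves \eqref{eq:V} for $t\le M$. For $t\ge M$, it follows from $\|V\|_4\le CM^{-1/2}$.

To prove \eqref{eq:VJ}, set $E(t)=\|\int_0^t(V(s)-V(0))\,d\mathcal J(s)\|_2$. By \eqref{eq:V}, we have $E(t)\le Ct/M$ for $t\le1$. For $t\le M$, splitting the integral at $t/2$ and using stationarity gives
\[
E(t)\le2E(t/2)+\|V(t/2)-V(0)\|_4\,\|\mathcal J(t/2)\|_4\le2E(t/2)+Ct/M .
\]
Hence $E(t)\le C\log M$ for $t\le M$. In this range, we also have $\|V(0)\mathcal J(t)\|_2\le C$. This proves \eqref{eq:VJ} for $t\le M$, and the general case follows by summing over intervals of length at most $M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:holder}]
The bound for $I$ follows from \eqref{eq:newton} and \eqref{eq:V}. For $X_M$, it suffices to show that $\|q_0(t)-q_0(0)\|_4\le Ct^{1/2}$. This is immediate for $t\le1$. Otherwise, take $\ell=\lceil t\rceil$ in the identity
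\[
q_0=\frac1\ell\sum_{i=1}^\ell q_i-\sum_{i=0}^{\ell-1}\Big(1-\frac i\ell\Big)r_i .
\]
By \eqref{eq:l2}, the increments of the two terms have $L^4$ norms at most $Ct\ell^{-1/2}$ and $C\ell^{1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:balance}}

The next lemma is a form of the Boltzmann--Gibbs principle \cite{Spo91} for the reflected lattice.

\begin{lem}\label{lem:BG}
Let $H(s,y)=\sum_m\psi_m(s,y)G^m$ be a finite sum, where the $G^m\in\cA$ are centered and the $\psi_m$ are smooth maps from $[0,t]$ to the Schwartz space. Set $\mathcal S(s,u)=T^{-1/2}\sum_{m,x}\psi_m(s,x/T)\widetilde G^m_x(u)$. Then
\[
\limsup_{M\to\infty}\Big\|\int_0^t\mathcal S(s,Ts)\,ds\Big\|_2\le\sqrt2\int_0^t\|\bP H(s,\cdot)\|_{L^2(\R;\cH)}\,ds .
\]
\end{lem}

\begin{proof}
Fix $\tau>0$. By \eqref{eq:l2}, $\mathcal S$ and $\partial_s\mathcal S$ are bounded in $L^2$. So, for $u\in[0,\tau]$, replacing $\mathcal S(s,Ts)$ by $\mathcal S(s,Ts+u)$ changes the integral by $O(\tau/T)$ in $L^2$. Averaging over $u$ and using stationarity, we find that
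\begin{equation}\label{eq:avg}
\Big\|\int_0^t\mathcal S(s,Ts)\,ds\Big\|_2\le\int_0^t\Big\|\frac1\tau\int_0^\tau\mathcal S(s,u)\,du\Big\|_2ds+O(\tau/T).
\end{equation}
The terms of $\mathcal S$ with $|x|\le T^{1/2}$ contribute $O(T^{-1/4})$, by \eqref{eq:l2}.

For the terms with $x>T^{1/2}$, couple the reflected lattice with a homogeneous lattice having the same initial data at the sites $i\ge1$. By Corollary \ref{cor:local}, we may evaluate these terms on the latter, at a cost of $o(1)$. By \eqref{eq:summable} and Lemma \ref{lem:group}, the second moment of their contribution to $\tau^{-1}\int_0^\tau\mathcal S(s,u)\,du$ then converges to
\[
\int_0^\infty\Big\|\frac1\tau\int_0^\tau\cU_uH(s,y)\,du\Big\|_\cH^2\,dy .
\]
The same argument, using the sites $i\le-2$, applies to the terms with $x<-T^{1/2}$ and gives the integral over $y<0$. Insert these limits into \eqref{eq:avg}, use $\sqrt A+\sqrt{A'}\le\sqrt{2(A+A')}$, and let $\tau\to\infty$. The lemma follows from the mean ergodic theorem and dominated convergence.
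\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:balance}]
Write $\sF=\sum_m\phi_m\ff_m$, where $\ff_m=(f_m,c_m)$. Let $\mathcal S$ be as in Lemma \ref{lem:BG}, with $H$ equal to $\kk[\partial_s\sF]+\jj[\partial_y\sF]$ minus its mean. By \eqref{eq:source} and summation by parts,
\[
\frac d{ds}\,\Xi_s(\sF(s))=\mathcal S(s,Ts)+T^{1/2}V(Ts)\sum_m\phi_m(s,0)\sum_x\mathfrak s_x[\ff_m](Ts)+O(T^{-1/2}).
\]
Here the error is in $L^2$. It arises from replacing the difference quotients of $\phi_m$ by $\partial_y\phi_m$, using \eqref{eq:l2}, and from replacing $\phi_m(s,x/T)$ by $\phi_m(s,0)$ in the boundedly many source terms.

Integrate over $s\in[0,t]$. By Lemma \ref{lem:BG}, the first term contributes at most the right side of \eqref{eq:balance}. In the second term, we use \eqref{eq:total} and replace each current by its mean. Since $T^{1/2}V(Ts)=\partial_sX_M(s)$, the result is
\[
2\int_0^t\sum_m\phi_m(s,0)\big(\overline\jj[f_m']-c_m\big)\,dX_M(s)=2\int_0^t\big\langle\jj[\sF(s,0)],\kk[\se_0]\big\rangle\,dX_M(s),
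\]
by \eqref{eq:ibp}. The error of this replacement is a finite sum of terms
\[
T^{-1/2}\int_0^{Tt}\phi_m(u/T,0)\,V(u)\,d\mathcal J(u),
\]
with $\mathcal J$ as in Lemma \ref{lem:young}. By integration by parts and \eqref{eq:VJ}, each has $L^2$ norm at most $CT^{1/2}M^{-1}\log M$. This tends to $0$ by Assumption \ref{ass:time}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:dos}}\label{app:dos}

\begin{proof}
\emph{Part 1.} Let $\E_\lambda$ denote expectation in $u$ under the probability density proportional to the integrand defining $n(\lambda)$ in \eqref{eq:gamma}. Then
\[
w=\lambda\,\E_\lambda[\tanh^2u],\qquad\frac\varrho n=\E_\lambda[\log\cosh2u],\qquad\partial_\lambda\E_\lambda[h(u)]=\lambda\Cov_\lambda\big(h(u),\tanh^2u\big).
\]
Both $\tanh^2u$ and $\log\cosh2u$ increase with $|u|$, so their covariance is nonnegative. Thus $\varrho/n$ is at least its value at $\lambda=0$, which is positive. Jensen's inequality gives
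\[
\frac\theta2\cdot\frac\varrho n\le\log\E_\lambda\big[(\cosh2u)^{\theta/2}\big]\le C+\frac{\lambda^2}2 .
\]
Moreover, $|w|\le|\lambda|$, $|w'|\le1+\lambda^2$, and $|(\varrho/n)'|\le|\lambda|\varrho/n$. Restricting the integral in \eqref{eq:gamma} to $\tanh^2u\ge1/2$ gives $n\le Ce^{-\lambda^2/4}$. This proves the first part, with bounds that are locally uniform in $\theta$.

\smallskip
\emph{Part 2.} Set $F(z)=\int_0^\infty s^{\theta-1}e^{-s^2/2+\mathrm izs}\,ds$. By \cite[Theorem 1.1]{Maz22} and the moment identities in its proof, the function
\[
\mu_\theta(\lambda)=\frac{\Gamma(\theta)\,e^{-\lambda^2/2}}{\theta\sqrt{2\pi}\,|F(\lambda)|^2}
\]
is a probability density, and $\E[f(\bL)_{00}]=\int f\,\partial_\theta(\theta\mu_\theta)$ for every polynomial $f$. It remains to check that $\theta\mu_\theta=n$. Writing $|F(\lambda)|^2$ as an integral over $(s,s')$ and substituting $\xi=ss'$ and $\zeta=s-s'$ gives
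\[
|F(\lambda)|^2=\int_0^\infty\int_\R\xi^{\theta-1}e^{-\xi-\zeta^2/2+\mathrm i\lambda\zeta}(\zeta^2+4\xi)^{-1/2}\,d\zeta\,d\xi .
\]
Insert $(\zeta^2+4\xi)^{-1/2}=(2\pi)^{-1/2}\int_\R e^{-y^2(\zeta^2+4\xi)/2}\,dy$, integrate over $\xi$ and $\zeta$, and set $y=\sinh u$. We obtain
\[
|F(\lambda)|^2=\Gamma(\theta)\int_\R(\cosh2u)^{-\theta}e^{-\lambda^2/(2\cosh^2u)}\,du,
\]
which is equivalent to $\theta\mu_\theta=n$. In particular, $\int n=\theta$.

\smallskip
\emph{Part 3.} Integration by parts gives $F''+zF'+\theta F=0$. On the real line, $\operatorname{Im}(F'\overline F)$ is therefore a multiple of $e^{-\lambda^2/2}$. By the duplication formula, its value at $0$ is $\sqrt{\pi/2}\,\Gamma(\theta)$. Hence $\partial_\lambda\arg F=\pi n$, and $\arg F$ increases by $\pi\theta$ along $\R$. By Watson's lemma, $F(z)\sim\Gamma(\theta)(-\mathrm iz)^{-\theta}$ as $z\to\infty$ in the closed upper half-plane. The argument principle then shows that $F$ has no zeros there.

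Consequently, the function
\[
\log F(z)+\int_\R n(\mu)\log\big(-\mathrm i(z-\mu)\big)\,d\mu
\]
is analytic in the upper half-plane, continuous up to $\R$ and real there, and tends to $\log\Gamma(\theta)$ at infinity. By reflection and Liouville's theorem, it is constant. Taking real parts gives $\log|F|^2=2\log\Gamma(\theta)-\bT n$, and so
\[
\log n=\bT n-\frac{\lambda^2}2-\log\big(\sqrt{2\pi}\,\Gamma(\theta)\big).
\]
Differentiating in $\theta$ and in $\lambda$, as permitted by the bounds from Part 1, proves the third part.
\end{proof}

\end{document}
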